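# Zariski equisingularity implies bi-Lipschitz triviality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex hypersurface which is generically Zariski equisingular along a submanifold is ambient bi-Lipschitz trivial along it, in every codimension. In particular, Zariski's canonical stratification is locally bi-Lipschitz trivial. This was known in codimensions one and two. We also show that two other features of the low-dimensional theory do not persist. A bi-Lipschitz trivial family in $\mathbb C^4$ need not be Zariski equisingular, and generic linear projections do not always compute Zariski's dimensionality type.

## 1. Introduction

Two plane curve germs have the same outer Lipschitz geometry exactly when they are equisingular. This is due to Pham and Teissier [PT] and, without analytic restrictions on the homeomorphism, to Neumann and Pichon [NP1]. In higher dimensions Zariski defined equisingularity by induction, through discriminants of generic projections [Z]. We determine how his notion is related to Lipschitz geometry.

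### Definitions

All germs are at $0$ unless stated otherwise. Let $V=\{f=0\}\subset\mathbb C^n$ be a reduced hypersurface germ and let $S\subset V$ be a smooth germ.

A *projection* is a holomorphic submersion germ $\pi:\mathbb C^n\to\mathbb C^{n-1}$. Its *direction* is $\ker d\pi_0$. It is *permissible* if it is finite on $V$ and immersive on $S$. In coordinates $(y,z)$ with $y=\pi$, the hypersurface is then given by a reduced Weierstrass polynomial in $z$. The zero set of the discriminant of this polynomial is denoted $\Delta_\pi$.

We use the following properties of Zariski's *dimensionality type* $\operatorname{dt}(V,p)$ ([Z], [H]; see [PP3, §2] for a summary).

* **(Z1)** It is an analytic invariant and is $0$ at smooth points. At a singular point,
$$\operatorname{dt}(V,p)=1+\operatorname{dt}(\Delta_\pi,\pi(p))$$
for *almost all* projections at $p$. This means all those whose jet of a certain finite order avoids a certain proper algebraic set.
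* **(Z2)** The sets $V_\sigma=\{\operatorname{dt}\ge\sigma\}$ are analytic, and $V_\sigma\setminus V_{\sigma+1}$ is empty or smooth of codimension $\sigma$ in $V$. These sets form the *canonical stratification*. The hypersurface is *generically Zariski equisingular* along $S$ exactly when $S$ lies in a stratum. In that case, if $V$ is singular, $\Delta_\pi$ is generically Zariski equisingular along $\pi(S)$ for almost all $\pi$.

Using generic linear projections at each step gives *generic linear* equisingularity. For families, one often also requires the projections to preserve the parameter. The following condition is implied by each of these variants.

**Definition 1.1.** Fix coordinates $(x,t)\in\mathbb C^{n-l}\times\mathbb C^l$, with $l\ge0$, such that $t|_S$ is a submersion. We say that $V$ is *equisingular along $S$* if either $V$ is smooth, or there is a set $\Pi$ of permissible projections of the form $(x,t)\mapsto(\pi'(x,t),t)$ such that:

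1. their directions are Zariski dense in $\mathbb P(\mathbb C^{n-l}\times 0)$;
2. for each $\pi\in\Pi$, we have $\pi(S)\subset\Delta_\pi$, and $\Delta_\pi$ is equisingular along $\pi(S)$, with the same $t$.

### Previous results

In every codimension, generic Zariski equisingularity implies topological triviality (Varchenko [V]), Whitney's conditions (Speder [S]) and arc-wise analytic triviality (Parusiński and Păunescu [PP1]). Mostowski [M] constructed bi-Lipschitz trivial stratifications, but they are not canonical.

Bi-Lipschitz triviality along Zariski's strata was known in two cases.

* In codimension one in $V$, it is the theorem of [PT].
* In codimension two, it was conjectured by Henry and Mostowski. Neumann and Pichon [NP2] proved it for families of isolated surface singularities, together with the converse. Parusiński and Păunescu [PP2] proved it for all families of surfaces in $\mathbb C^3$.

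Generic linear projections are known to suffice in codimension at most two ([BH], [PP3]). Whether they always suffice is recorded as an open problem in [PP3] and [PP4].

### New results

**Theorem A.** *Let $V$ be equisingular along $S$, in any codimension.*

1. *Every Lipschitz vector field on $S$ extends to a Lipschitz vector field on $(\mathbb C^n,0)$ tangent to $V$.*
2. *In any coordinates $(x,\tau)$ with $S=\{x=0\}$, there is a bi-Lipschitz homeomorphism germ $\Phi(x,\tau)=(\Phi_\tau(x),\tau)$, with $\Phi_0=\mathrm{id}$ and $\Phi_\tau(0)=0$, such that*
$$C^{-1}|f(x,0)|\le|f(\Phi(x,\tau))|\le C|f(x,0)|.$$
*In particular, $(\mathbb C^n,V)$ is bi-Lipschitz trivial along $S$.*
3. *If $S$ is a stratum of the canonical stratification, the fields can be chosen tangent to all strata, and $\Phi$ can be chosen to trivialize all strata simultaneously.*

The converse fails in the first dimension not covered by [NP2].

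**Theorem B.** *The family of hypersurfaces in $\mathbb C^4$ given by*
$$x_1(x_1-x_3^2)(x_1-2x_3^2)\cdot x_2(x_2-x_4^2)\bigl(x_2-(2+t)x_4^2\bigr)=0$$
*is trivialized near $t=0$ by a Lipschitz vector field. It is neither generically nor generically linearly Zariski equisingular along the $t$-axis.*

The question about linear projections also has a negative answer. Put $Q=x_1x_3-x_2^2$ and
$$g=x_1\,x_4(x_4-2x_2x_5^2)(x_4-x_3x_5^2)\;Q\,(Q-x_1^4)(Q-x_1^3x_2).$$

**Theorem C.** *Let $V=\{g(x_1,x_2,x_3+tx_1^2,x_4,x_5)=0\}\subset\mathbb C^6$. Along the $t$-axis, $V$ is analytically trivial, hence generically Zariski equisingular, but it is not generically linearly Zariski equisingular. For a generic linear projection $\pi$,*
$$\operatorname{dt}(V,0)\le4<5=1+\operatorname{dt}(\Delta_\pi,0).$$
*Generic linear equisingularity therefore depends on the coordinates.*

The failures of equisingularity in Theorems B and C hold whether or not projections are required to preserve $t$. Both examples have non-isolated singularities. We do not settle the question about linear projections in codimension three. Nor do we claim that the canonical stratification satisfies Mostowski's conditions.

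### Method

A Lipschitz field tangent to $\Delta_\pi$ lifts to $V$, but the lift need not be Lipschitz. We show that it is Lipschitz on the set of points where $\pi$ is transverse to $V$ at all scales. Any bounded number of points lie in this set for one of finitely many projections. The finiteness principle of Fefferman and Shvartsman then produces a single Lipschitz field, so the lifts from different projections never have to be compared.

## 2. Preliminaries

We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the points and radii under consideration. We write $A\asymp B$ if also $B\lesssim A$.

A vector field is a map $v$ to $\mathbb C^n$. It acts on holomorphic functions by $v(h)=\sum v_j\partial_jh$. It is *tangent* to a pure-dimensional analytic set $Z$ if $v(p)\in T_pZ$ at all smooth points $p$. For continuous $v$ it suffices to check this on a dense subset. Hence tangency to $Z$ is equivalent to tangency to each irreducible component.

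We quote two theorems.

**Finiteness principle** [FS, Theorem 1.1]. *Let $F$ assign a nonempty compact convex subset of $\mathbb R^d$ to each point of a metric space. Suppose that on every subset of at most $2^d$ points there is an $L$-Lipschitz map $v$ with $v(p)\in F(p)$. Then there is such a map on the whole space, with Lipschitz constant at most $\gamma(d)L$.*

**Uniform finiteness** (Gabrielov; see [BM, §3]). *The fibres of a compact semianalytic set under a linear projection have a uniformly bounded number of connected components.*

We also use the elementary estimate
$$\sup_{|z-z_0|\le R}\ \prod_{j=1}^m|z-\xi_j|\ \asymp\ \prod_{j=1}^m\bigl(R+|\xi_j-z_0|\bigr),\tag{1}$$
with constants depending only on $m$. It holds because the disc contains a point at distance $\gtrsim R$ from all the $\xi_j$.

**Lemma 2.1.** *The flow of a Lipschitz field tangent to $Z$ preserves $Z$. If the field is tangent to $Z$ and $Z'$, it is tangent to each irreducible component of $Z\cap Z'$.*

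*Proof.* Let $d=\dim Z$. The points whose trajectories meet $\operatorname{Sing}Z$ lie in a Lipschitz image of $\operatorname{Sing}Z\times(\text{interval})$. This set has zero $2d$-dimensional Hausdorff measure. The remaining points of $Z$ are therefore dense in $Z$, and they stay in $Z$ by uniqueness of trajectories. By continuity the flow preserves $Z$.

In the second situation the flow preserves $Z\cap Z'$, so the field is tangent to this set at its smooth points. ∎

## 3. Differences of roots

In §§3–4, $P(y,z)$ is a reduced Weierstrass polynomial of degree $m$ in $z$, with discriminant locus $\Delta$. Its roots $\xi_1,\dots,\xi_m$ are locally holomorphic off $\Delta$. We fix a Lipschitz field $w$ on $y$-space tangent to $\Delta$.

**Proposition 3.1.** *Near $0$ and off $\Delta$,*
$$|w(\xi_i-\xi_j)|\lesssim|\xi_i-\xi_j|\qquad\text{and}\qquad|w(\xi_i)|\lesssim1.$$

We first need a distortion estimate.

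**Lemma 3.2.** *Consider a monic polynomial whose coefficients are holomorphic near a compact polydisc. Let $D$ be a disc of radius $\rho$ in an affine complex line, contained in the polydisc, on which the discriminant has no zero. Let $h$ be a difference of two distinct roots over $D$. Then the derivative of $\log h$ along $D$ at its centre has modulus at most $C/\rho$, with $C$ independent of $D$.*

*Proof.* For a real segment in the polydisc, consider the triples $(y,\xi,\xi')$ such that $y$ lies on the segment, $\xi$ and $\xi'$ are roots over $y$, and $\xi-\xi'$ is real. By uniform finiteness, this set has a bounded number of components.

Over a segment in $D$, the graphs of the roots are disjoint. Points at which $h$ is real, but a continuous determination of $\arg h$ takes different values, therefore give different components. Hence the harmonic function $\arg h$ has uniformly bounded oscillation on $D$. The gradient estimate for harmonic functions finishes the proof. ∎

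*Proof of Proposition 3.1.* The second estimate follows from the first, since $\sum\xi_i$ is holomorphic. For the first we may assume $m\ge2$, so that $0\in\Delta$. Let $\delta$ be a reduced equation of $\Delta$.

**Step 1: a good line through each point.** This step is a variant of Mostowski's regular projection theorem [M].

Choose $u_0$ with $\delta(su_0)\not\equiv0$. By Weierstrass preparation there is a small $r>0$ such that
$$\delta(y+su)=\text{unit}\cdot\prod_k\bigl(s-s_k(y,u)\bigr),\qquad|s_k|\le r/2,$$
for $|s|\le3r$ and $(y,u)$ near $(0,u_0)$.

Let $D(y,u)$ be the discriminant of $s\prod_k(s-s_k)$. If $y\notin\Delta$, then $D(y,\cdot)\not\equiv0$. Indeed, by Sard's theorem almost every line through $y$ meets $\Delta$ transversally, at smooth points only.

Write $D=\sum c_\alpha(y)(u-u_0)^\alpha$. The ideal generated by the $c_\alpha$ is generated by those with $|\alpha|\le A$, for some $A$. By Krull's intersection theorem, $D$ belongs to the ideal that these generate in $\mathbb C\{y,u-u_0\}$. So for a fixed small $\eta>0$ and all small $y$,
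$$\sup_{|u-u_0|\le3\eta}|D(y,u)|\lesssim\max_{|\alpha|\le A}|c_\alpha(y)|\lesssim\max_{|u-u_0|\le\eta}|D(y,u)|.$$

Fix $y\notin\Delta$ and choose $u$ attaining the last maximum. By Cauchy's estimate, $D(y,\cdot)$ has no zero on a ball about $u$ whose radius is independent of $y$. Lemma 3.2 gives
$$|d_us_k|\lesssim|s_k|,\qquad|d_u(s_j-s_k)|\lesssim|s_j-s_k|.\tag{2}$$

**Step 2: the motion of the intersection points.** At $p_k=y+s_ku$ the line is transverse to $\Delta$. Let $\lambda_k$ be the covector $d\delta/d\delta(u)$ at $p_k$. Differentiating $\delta(y+s_ku)=0$ with respect to $u$ gives $d_us_k=-s_k\lambda_k$. Thus (2) yields
$$|\lambda_k|\lesssim1,\qquad|s_k|\,|\lambda_j-\lambda_k|\lesssim|s_j-s_k|.$$

Put $e=w(y)$ and $a_k=-\lambda_k(e)$, so that $e+a_ku$ is tangent to $\Delta$ at $p_k$. Since $\lambda_k(w(p_k))=0$, we have
$$a_k=\lambda_k\bigl(w(p_k)-e\bigr),\qquad a_j-a_k=\lambda_j\bigl(w(p_j)-w(p_k)\bigr)+(\lambda_j-\lambda_k)\bigl(w(p_k)-e\bigr).$$
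As $w$ is Lipschitz, it follows that
$$|a_k|\lesssim|s_k|,\qquad|a_j-a_k|\lesssim d_{jk}:=|s_j-s_k|.\tag{3}$$

We interpolate these values in the manner of Whitney (compare [PP1]). Set
$$r_k=|s-s_k|,\quad\rho=\min_kr_k,\quad\omega_k=\frac{r_k^{-2}}{\sum_jr_j^{-2}},\quad a(s)=\sum_k\omega_ka_k.$$
Note that $\omega_k\le\rho^2/r_k^2$. With $b_k=-1/\overline{(s-s_k)}$, differentiation gives
$$\bar\partial a=\sum_{j<k}\omega_j\omega_k(a_j-a_k)(b_j-b_k).$$
Since $|b_j-b_k|=d_{jk}/(r_jr_k)$, we obtain from (3)
$$\frac{|\bar\partial a|}{\rho}\lesssim\sum_{j<k}\frac{d_{jk}^2\,\rho^3}{r_j^3r_k^3}\lesssim\kappa(s):=\sum_{j<k}\frac{d_{jk}^2}{(d_{jk}+r_k)^3}.\tag{4}$$
The substitution $\zeta=s_k+d_{jk}\zeta'$ in each term shows that
$$\sup_s\int_{\mathbb C}\frac{\kappa(\zeta)}{|\zeta-s|}\,dA(\zeta)\lesssim1.\tag{5}$$

**Step 3: a maximum principle.** For $|s|\le r$ with $s\notin\{s_k\}$, and for each of the $m(m-1)$ differences $h=\xi_i-\xi_j$, put
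$$\varphi_h(s)=\frac{dh\bigl(e+a(s)u\bigr)}{h},\qquad\text{evaluated at }y+su.$$
These functions are defined locally and are permuted by monodromy. They have three properties.

* By Lemma 3.2, $|\partial_s\log h|\lesssim1/\rho$. Hence $|\bar\partial\varphi_h|\lesssim\kappa$ by (4).
* On $|s|=r$ we have $|\varphi_h|\lesssim1$, since $y+su$ stays in a fixed compact set disjoint from $\Delta$.
* Each $\varphi_h$ is bounded near $s_k$, possibly not uniformly in $y$. To see this, use $\delta$ as one of the coordinates near $p_k$. After a substitution $\delta=\sigma^q$, the roots become holomorphic and $h$ becomes a power of $\sigma$ times a unit. On the line, $|\delta|\asymp r_k$ and $d\delta(e+a(s)u)=O(r_k)$. This gives the boundedness.

Therefore $M=1+\sup_{h,s}|\varphi_h(s)|$ is finite. Let $E_\nu$ be the $\nu$-th elementary symmetric function of the $\varphi_h$. It is single-valued, bounded, and smooth off the $s_k$. It satisfies $|\bar\partial E_\nu|\lesssim M^{\nu-1}\kappa$, and $|E_\nu|\lesssim1$ on $|s|=r$.

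Apply the Cauchy–Pompeiu formula. Small circles about the $s_k$ contribute nothing in the limit, so (5) gives $|E_\nu|\lesssim M^{\nu-1}$. The usual bound for the roots of a monic polynomial now gives
$$M\le1+2\max_\nu\sup|E_\nu|^{1/\nu}\lesssim M^{1-1/(m(m-1))}.$$
Hence $M\lesssim1$.

Finally, (3) gives $|a(0)|\lesssim\rho(0)$. At the point $y$ we conclude that
$$|w(h)/h|\le|\varphi_h(0)|+|a(0)|\,|\partial_s\log h|\lesssim1.\qquad∎$$

## 4. The lifted field is Lipschitz at good points

Let $V=\{P=0\}$, and use the norm $\max(|y|,|z|)$. For $p=(y_p,z_p)\in V$, let $k=k(p)$ be the multiplicity of $z_p$ as a root of $P(y_p,\cdot)$. Near $p$, the hypersurface $\{\partial_z^{k-1}P=0\}$ is a graph over $y$-space. Define
$$\tilde w(p)=\bigl(w(y_p),c_p\bigr)$$
to be the vector tangent to this graph that lies over $w(y_p)$. If $y_p\notin\Delta$ and $z_p=\xi_j(y_p)$, then $c_p=w(\xi_j)(y_p)$.

Fix a constant $K$ and a small $R_0>0$. We call $p\in V$ *good* if
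$$\sup_{|q-p|\le R}|P(q)|\le K\sup_{|z-z_p|\le R}|P(y_p,z)|\qquad\text{for all }0<R\le2R_0.\tag{6}$$
Letting $R\to0$ shows that $k(p)=\operatorname{mult}_pV$ at a good point.

**Proposition 4.1.** *The field $\tilde w$ is bounded and Lipschitz on the set of good points near $0$.*

*Proof.* Let $p$ be good. Put
$$e=w(y_p),\qquad\mu_j=|\partial_z^jP(p)|,\qquad M(R)=\max_{1\le j\le m}\mu_jR^j.$$
By (6) and Cauchy's estimates, for $R\le R_0$ and $|\alpha|\le m+1$,
$$|\partial^\alpha P(q)|\lesssim M(R)R^{-|\alpha|}\qquad\text{if }|q-p|\le R.\tag{7}$$

For $y\notin\Delta$, choose a root $\xi_*$ over $y$ nearest to $z_p$, and put $c(y)=w(\xi_*)(y)$. By Proposition 3.1, $c$ is bounded and
$$|c(y)-w(\xi_j)(y)|\lesssim|\xi_*-\xi_j|\le2|\xi_j-z_p|.\tag{8}$$
We will show that $c$ is close to a holomorphic function at each scale, and then apply the Schwarz lemma.

Differentiating $P=\prod(z-\xi_i)$ gives
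$$\partial_{w(y)}P(y,z)+c(y)\,\partial_zP(y,z)=\sum_j\bigl(c(y)-w(\xi_j)(y)\bigr)\prod_{i\ne j}(z-\xi_i).$$
Suppose $|(y,z)-p|\le R$. By (8), (1) and (7), the right side has modulus
$$\lesssim\prod_i\bigl(R+|\xi_i-z_p|\bigr)\lesssim M(R).$$
Replacing $w(y)$ by $e$ changes the left side by $O(M(R))$, again by (7). Cauchy's estimate in the variable $z$ then gives, for $1\le j\le m$ and $|y-y_p|\le R$,
$$\bigl|\partial_e\partial_z^{j-1}P(y,z_p)+c(y)\,\partial_z^jP(y,z_p)\bigr|\lesssim M(R)R^{1-j}.\tag{9}$$

Divide $[0,R_0]$ into at most $m$ intervals, on each of which $M(R)=\mu_jR^j$ for a single $j$. Let $[A,B]$ be one of them. By (7) with $R=B$, we have $|\nabla\partial_z^jP|\lesssim\mu_j/B$ within distance $B$ of $p$. So there is a uniform $\varepsilon\in(0,1)$ such that $|\partial_z^jP(y,z_p)|\ge\mu_j/2$ for $|y-y_p|\le\varepsilon B$. On this ball the function
$$g_j(y)=-\frac{\partial_e\partial_z^{j-1}P(y,z_p)}{\partial_z^jP(y,z_p)}$$
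is holomorphic. By (9),
$$|c(y)-g_j(y)|\lesssim\max(A,|y-y_p|)\qquad\text{for }|y-y_p|\le\varepsilon B,\ y\notin\Delta.\tag{10}$$

Let $\operatorname{osc}(R)$ be the oscillation of $c$ on $\{|y-y_p|\le R\}\setminus\Delta$. We claim that $\operatorname{osc}(R)\lesssim R$ for $0<R\le R_0$. This holds at $R=R_0$, since $c$ is bounded.

Suppose the claim holds at the right endpoint $B$ of one of our intervals. By (10), $g_j$ has oscillation $\lesssim B$ on the ball of radius $\varepsilon B$. By the Schwarz lemma, it has oscillation $\lesssim R$ on the ball of radius $R\le\varepsilon B$. Using (10) again, we get $\operatorname{osc}(R)\lesssim R$ for $A\le R\le\varepsilon B$. For $\varepsilon B\le R\le B$ the same bound follows from monotonicity. So the claim holds on $[A,B]$. There are at most $m$ intervals, so descending induction proves the claim with a constant independent of $p$.

On the lowest interval, $A=0$ and $j=k(p)$. There (10) shows that $c(y)\to g_j(y_p)=c_p$ as $y\to y_p$. Thus $c_p$ is bounded and $|c(y)-c_p|\lesssim|y-y_p|$. Together with (8), this gives
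$$|\tilde w(q)-\tilde w(p)|\lesssim|q-p|\qquad\text{for all }q\in V\text{ near }0\text{ with }y_q\notin\Delta.$$
Such points $q$ are dense in $V$. If $p'$ is another good point, apply this inequality at both $p$ and $p'$ and let $q\to p'$. ∎

## 5. Proof of Theorem A

The inductive step is the following theorem.

**Theorem 5.1.** *Let $\Pi$ be a set of permissible projections preserving $t$ and satisfying condition 1 of Definition 1.1. Let $\mathcal Z$ be a finite family of irreducible analytic germs in $V$. Suppose that, for each $\pi\in\Pi$, every Lipschitz field on $\pi(S)$ extends to a Lipschitz field tangent to $\Delta_\pi$ and to all $\pi(Z)$, $Z\in\mathcal Z$.*

*Then every Lipschitz field on $S$ extends to a Lipschitz field tangent to $V$ and to all $Z\in\mathcal Z$.*

Each $\pi$ comes with its own coordinates $(y,z)$ and its own Weierstrass polynomial, hence with its own notion of a good point.

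**Lemma 5.2.** *Under the hypotheses of Theorem 5.1, let $N\ge1$. There are a finite set $\Pi_0\subset\Pi$ and constants $K,R_0$ such that any $N$ points of $V$ near $0$ are simultaneously good for some $\pi\in\Pi_0$.*

*Proof.* Let $H=\mathbb C^{n-l}\times0$. The order $\nu$ of $f|_H$ at $0$ is finite, because $H$ contains the central fibre of a permissible projection. For $p\in V$, let $f_{p,k}$ be the degree $k$ Taylor form of $f|_{p+H}$ at $p$. Put
$$\Lambda_p(R)=\sum_{k=1}^{\nu}\|f_{p,k}\|R^k,$$
where the norm is the supremum on the unit sphere of $H$. We first show that, for small $p$ and $R$,
$$|f(q)|\lesssim\Lambda_p(R)\qquad\text{if }|q-p|\le R.\tag{11}$$

For $q\in p+H$ this is Taylor's formula: the remainder is absorbed because $\|f_{p,\nu}\|$ is bounded below. This settles the case $l=0$.

If $l>0$, fix one $\pi\in\Pi$ and work in its coordinates. The hypothesis provides Lipschitz fields $w_1,\dots,w_l$ tangent to $\Delta_\pi$ with $w_i(t_j)=\delta_{ij}$ at $0$. After multiplication by a Lipschitz matrix, this equality holds everywhere.

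Let $y\notin\Delta_\pi$ with $|y-y_p|\le R$. Flow for unit time along the constant linear combination $\sum_i(t_i(p)-t_i(y))w_i$. This takes $y$ to a point $y'$ with $t(y')=t(p)$ and $|y'-y|\lesssim R$. The trajectory avoids $\Delta_\pi$ by Lemma 2.1, and each root moves by $O(R)$ by Proposition 3.1. Hence (1) gives
$$\sup_{|z-z_p|\le R}|P(y,z)|\lesssim\sup_{|z-z_p|\le R}|P(y',z)|\lesssim\Lambda_p(R).$$
By continuity, this proves (11).

Let $u_\pi$ be a unit vector in the direction of $\pi$. By Zariski density there is a finite set $\Pi_0\subset\Pi$ such that no nonzero form of degree at most $N\nu^2$ on $H$ vanishes at all $u_\pi$, $\pi\in\Pi_0$.

Given $p_1,\dots,p_N$, multiply together the forms $f_{p_i,k}/\|f_{p_i,k}\|$, over all $i$ and all $k\le\nu$ with $f_{p_i,k}\ne0$. These products lie in a compact set of nonzero forms. So for some $\pi\in\Pi_0$ the product has modulus at least $c$ at $u_\pi$, where $c>0$ is uniform. Every factor has modulus at most $1$ there, hence at least $c$. For each $p=p_i$, Cauchy's estimates now give
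$$\Lambda_p(R)\lesssim\sup_{|s|\le R}|f(p+su_\pi)|.\tag{12}$$

The fibre of $\pi$ through $p$ has a parametrization $\gamma$ with $|\gamma(s)-p-su_\pi|\le\varepsilon|s|$. Here $\varepsilon$ is as small as we wish once $p$ and $s$ are small. By (11) and Cauchy's estimate,
$$|f(\gamma(s))-f(p+su_\pi)|\lesssim\varepsilon\Lambda_p(R)\qquad\text{for }|s|\le R.$$
For small $\varepsilon$, (12) therefore holds with $\gamma(s)$ in place of $p+su_\pi$.

Combining this with (11) gives (6). Indeed, $P$ is $f$ times a unit, the coordinate change is bi-Lipschitz, and multiplying $R$ by a constant changes $\Lambda_p(R)$ by a bounded factor. ∎

*Proof of Theorem 5.1.* We may add $S$ and the irreducible components of $V$ to $\mathcal Z$. The latter project onto the whole base, so the hypothesis still holds.

Let $e$ be a Lipschitz field on $S$. Apply Lemma 5.2 with $N=2^{2n}$. For each $\pi\in\Pi_0$, choose an extension $w_\pi$ of $d\pi(e)$ as in the hypothesis, and let $\tilde w_\pi$ be its lift from §4. By Proposition 4.1 there is a single constant $L$ such that each $\tilde w_\pi$ is bounded by $L$ and $L$-Lipschitz on the points good for $\pi$.

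For $Z\in\mathcal Z$, let $Z^\circ$ be the set of smooth points of $Z$ near which $\operatorname{mult}V$ is constant on $Z$. It is open and dense in $Z$. For $p\in V$ near $0$, define a compact convex set
$$F(p)=\bigl\{v\in\mathbb C^n:\ |v|\le L,\quad v\in T_pZ\text{ whenever }p\in Z^\circ,\quad v=e(p)\text{ if }p\in S^\circ\bigr\}.$$

We claim that $\tilde w_\pi(p)\in F(p)$ if $p$ is good for $\pi$. Let $p\in Z^\circ$. Since $k(p)=\operatorname{mult}_pV$, the function $\partial_z^{k(p)-1}P$ vanishes on $Z$ near $p$. So the germ $(Z,p)$ lies in the graph used to define $\tilde w_\pi(p)$. It projects isomorphically onto a local irreducible component of $\pi(Z)$, to which $w_\pi$ is tangent. Hence $\tilde w_\pi(p)\in T_pZ$. If $Z=S$, the vectors $\tilde w_\pi(p)$ and $e(p)$ lie in $T_pS$ and have the same projection, so they are equal. This proves the claim.

By Lemma 5.2, every $F(p)$ is therefore nonempty, and $F$ has an $L$-Lipschitz selection on any $2^{2n}$ points. The finiteness principle gives a Lipschitz selection $v$ on a neighbourhood of $0$ in $V$. Extend its real coordinates to Lipschitz functions on $\mathbb C^n$ by McShane's theorem. By continuity, $v$ is tangent to every $Z\in\mathcal Z$ and equals $e$ on $S$. ∎

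*Proof of Theorem A.*

**Part 1.** If $V$ is smooth, straighten the pair $S\subset V$ and extend the field by translation. Otherwise use induction on $n$ and Theorem 5.1 with $\mathcal Z=\emptyset$.

**Part 2.** Extend the fields $\partial/\partial\tau_j$ on $S$ to Lipschitz fields $v_j$ tangent to $V$. After multiplication by a Lipschitz matrix equal to the identity on $S$, we may assume $v_j(\tau_i)=\delta_{ij}$.

For a fixed value $\tau$, let $\Phi(x,\tau)$ be the image of $(x,0)$ under the time-one flow of the constant linear combination $\sum\tau_jv_j$. By Gronwall's inequality, $\Phi$ is Lipschitz in $(x,\tau)$. So is its inverse, which is obtained from the reverse flow.

The Weierstrass polynomial $z(z-f)$ over $\mathbb C^n$ has discriminant locus $V$. Proposition 3.1 therefore gives $|v_j(f)|\lesssim|f|$. Integrating along trajectories gives the stated inequalities.

**Part 3.** We prove by induction on $n$ that the extension in Part 1 can be chosen tangent to the closures of all strata. We may assume that $V$ is singular. Let $\mathcal Z$ consist of the irreducible components at $0$ of the closures of the strata in $\operatorname{Sing}V$. In each of these strata choose a countable dense set of points.

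In the Fréchet space of entire maps $\pi:\mathbb C^n\to\mathbb C^{n-1}$ with $\pi(0)=0$, impose the following conditions.

* The map $\pi$ is permissible at $0$, and is generic in the sense of (Z1) at $0$ and at every chosen point.
* For each chosen point $q$, the fibre through $q$ meets $V\setminus\{q\}$ only at smooth points, and transversally.

The first condition is open and dense at each point. The second is open on each compact subset of $V\setminus\{q\}$. It is dense by Sard's theorem, because the map $(x,A)\mapsto(\pi+A)(x)-(\pi+A)(q)$, with $A$ linear, is a submersion for $x\ne q$. By Baire's theorem, the maps satisfying all the conditions form a dense set $\Pi$.

Let $\pi\in\Pi$ and let $q$ be a chosen point close to $0$. The germ of $\Delta_\pi$ at $\pi(q)$ is the discriminant locus of the germ $(V,q)$. Thus
$$\operatorname{dt}(\Delta_\pi,\pi(q))=\operatorname{dt}(V,q)-1.$$
Let $Z\in\mathcal Z$ have codimension $\sigma$ in $V$. Then $\pi(Z)$ lies in $(\Delta_\pi)_{\sigma-1}$, does not lie in $(\Delta_\pi)_\sigma$, and has codimension $\sigma-1$ in $\Delta_\pi$. By (Z2) it is a component of the closure of a stratum. The same formula at $0$ shows that $\pi(S)$ is the stratum through $0$.

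The induction hypothesis and Theorem 5.1 now give the required fields. By Lemma 2.1 their flows preserve each $V_\sigma$. So the construction of Part 2 trivializes all strata. ∎

## 6. The two counterexamples

Both examples use the fact that a generic discriminant detects when three nearby singular loci become aligned.

Use coordinates $(a,b,\sigma_1,\sigma_2,\tau)$ on $\mathbb C^5$. In this section $O(k)$ denotes a holomorphic function vanishing to order at least $k$ along the $\tau$-axis.

**Lemma 6.1.** *Let $W\subset\mathbb C^5$ be a hypersurface whose singular set contains*
$$S_0=\{a=b=0\},\qquad S_i=\{a=\alpha_i,\ b=\beta_i\}\quad(i=1,2),$$
*where $\alpha_i,\beta_i=O(M)$ and $M\ge2$. Assume the following after restriction to $S_0$.*

1. *At $\tau=0$, the degree $M$ parts $\alpha,\beta$ of $\alpha_1,\beta_1$ are linearly independent.*
2. *There are a holomorphic function $\lambda$ and a nonzero form $\gamma(\sigma_1,\sigma_2)$ of degree $k$, with $M\le k\le2M-2$, such that*
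$$\alpha_2=\lambda\alpha_1+O(k+1),\qquad\beta_2=\lambda\beta_1+\tau\gamma+O(k+1).$$

*Then $W$ is not equisingular along any smooth germ of positive dimension, either with $l=0$ or with parameter $\tau$. In particular, $\operatorname{dt}(W,0)=4$.*

*Proof.* Let $\pi$ be a projection that is finite on $W$, with direction $u$. The rational function $\alpha/\beta$ on $\mathbb P^1$ is nonconstant. So the following conditions hold on a dense Zariski open set of directions, both in $\mathbb P^4$ and in $\mathbb P(\ker d\tau)$:

* $da(u)\ne0$;
* the form $db(u)\,\alpha-da(u)\,\beta$ has a simple linear factor that does not divide $\gamma$.

By Definition 1.1 and Theorem A, it suffices to show that, for such $\pi$, every Lipschitz field tangent to $\Delta_\pi$ vanishes at $0$.

The images $\pi(S_i)$ are smooth hypersurfaces contained in $\Delta_\pi$, so they are components of it. We compute their intersections.

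Let $U$ be a holomorphic field tangent to the fibres of $\pi$, with $U(0)=u$. Let $q(s)$ be its trajectory from $q\in S_0$. By the implicit function theorem, the equation $(a-\alpha_i)(q(s))=0$ has a unique small solution, and this solution is
$$s=\alpha_i(q)/U(a)(q)+O(2M-1).$$
Substitute it into $(b-\beta_i)(q(s))=0$. Identifying $S_0$ with $\pi(S_0)$, we find that $\pi(S_0)\cap\pi(S_i)$ is the zero set of a function
$$G_i=U(b)\,\alpha_i-U(a)\,\beta_i+O(2M-1).$$
Since $2M-1\ge k+1$,
$$G_2-\lambda G_1=-U(a)\,\tau\gamma+O(k+1).\tag{13}$$

After a linear change of $(\sigma_1,\sigma_2)$, we may assume that the simple factor is $\sigma_2$. Substitute $\sigma_2=\sigma_1\theta$ and apply the implicit function theorem to $G_1/\sigma_1^M$. This shows that $\{G_1=0\}$ has a smooth component
$$\Gamma=\{\sigma_2=\sigma_1\theta(\sigma_1,\tau)\},\qquad\theta(0,0)=0.$$
Since $\gamma(1,0)\ne0$, equation (13) gives
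$$G_2|_\Gamma=\sigma_1^k\,\bigl(\tau\cdot\text{unit}+\sigma_1\cdot\text{holomorphic}\bigr).$$
So $\pi(\Gamma)\cap\pi(S_2)$ consists of two smooth curves with distinct tangents at $0$. By Lemma 2.1, a Lipschitz field tangent to $\Delta_\pi$ is tangent to $\pi(\Gamma)$, and then to both curves. It therefore vanishes at $0$.

The last assertion of the lemma follows from (Z2). ∎

*Proof of Theorem B.* Let $\chi$ be a smooth compactly supported function on $\mathbb C$, equal to $1$ near $2$ and to $0$ near $0$ and $1$. Consider the field
$$\frac{\partial}{\partial t}+x_4^2\,\chi\!\left(\frac{x_2}{x_4^2}\right)\frac{\partial}{\partial x_2},$$
with the second term extended by zero to $x_4=0$. It is continuous, and its first derivatives are bounded off $x_4=0$, so it is Lipschitz. For small $t$ it is tangent to all six components and to the $t$-axis. Hence it trivializes the family, as in the proof of Theorem A.

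On the other hand, Lemma 6.1 applies to the total space with
$$a=x_1,\quad b=x_2,\quad\tau=t,\quad(\alpha_1,\beta_1)=(x_3^2,x_4^2),\quad(\alpha_2,\beta_2)=\bigl(2x_3^2,(2+t)x_4^2\bigr).$$
Here $M=k=2$, $\lambda=2$ and $\gamma=x_4^2$. ∎

*Proof of Theorem C.* The automorphism replacing $x_3$ by $x_3+tx_1^2$ identifies $V$ with $\{g=0\}\times\mathbb C$ and fixes the $t$-axis. Thus the $t$-axis lies in a stratum, and $\operatorname{dt}(V,0)\le4$.

In the product coordinates, $V$ is also generically linearly equisingular along this axis. Indeed, a linear shear of $t$ preserves the product and makes the direction of a given permissible linear projection lie in $\{t=0\}$. So all successive linear discriminants are again products.

Now use the original coordinates. Let $\pi$ be a linear projection, finite on $V$, with direction $(1,u_2,\dots,u_6)$ and $u_2^2\ne u_3$. The case $u_6=0$ is allowed. Identify the target with $\{x_1=0\}$, with coordinates $(y_2,\dots,y_5,\tau)$. The fibres are the lines
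$$x_1=s,\qquad x_j=y_j+u_js\quad(2\le j\le5),\qquad t=\tau+u_6s.$$
All remaining assertions follow once we show that $W=\Delta_\pi$ satisfies the hypotheses of Lemma 6.1.

First, the component $x_1=0$ of $V$ meets the three components involving $x_4$. This shows that $W$ contains
$$B_0=\{y_4=0\},\qquad B_1=\{y_4=2y_2y_5^2\},\qquad B_2=\{y_4=y_3y_5^2\}.$$

Next, on a fibre with $y_2\ne0$, the three factors involving $Q$ become $s\,\bigl(y_3-y_2H_i(s/y_2)\bigr)$, for $i=0,1,2$. Here
$$H_i(\zeta)=\frac1\zeta+2u_2+(u_2^2-u_3)\zeta-\tau y_2\zeta^2-u_6y_2^2\zeta^3+y_2^2e_i(\zeta),$$
$$e_0=0,\qquad e_1=\zeta^3,\qquad e_2=\zeta^3\Bigl(\frac1\zeta+u_2\Bigr).$$

Choose $\zeta_0$ with $\zeta_0^{-2}=u_2^2-u_3$. At $y_2=0$ it is a nondegenerate critical point of each $H_i$, with second derivative $2\zeta_0^{-3}$. So $H_i$ has a unique critical point near $\zeta_0$, and the critical value $K_i(y_2,\tau)$ is holomorphic. When $y_3=y_2K_i$ and $y_2\ne0$, the corresponding factor has a small double root in $s$. Hence $W$ contains the smooth hypersurfaces
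$$A_i=\{y_3=y_2K_i(y_2,\tau)\}.$$
It follows that $S_i=A_i\cap B_i$ lies in $\operatorname{Sing}W$.

Let $\zeta_*$ be the critical point of $H_0$, and put $\lambda=1/\zeta_*+u_2$. Taylor expansion in $y_2$ gives
$$\zeta_*=\zeta_0+\tau\zeta_0^4y_2+O(2),\qquad\lambda=\frac1{\zeta_0}+u_2-\tau\zeta_0^2y_2+O(2),$$
$$K_0=2\Bigl(\frac1{\zeta_0}+u_2\Bigr)-\tau\zeta_0^2y_2+O(2),\qquad K_i-K_0=y_2^2e_i(\zeta_*)+O(4).$$

Take the coordinates $a=y_3-y_2K_0$, $b=y_4$ and $(\sigma_1,\sigma_2)=(y_2,y_5)$. Then
$$\alpha_i=y_2(K_i-K_0),\qquad\beta_1=2y_2y_5^2,\qquad\beta_2=y_3y_5^2,$$
and all four functions are $O(3)$. On $S_0$ we have
$$\alpha_1=\zeta_0^3y_2^3+O(4),\qquad\alpha_2=\lambda\alpha_1+O(5),$$
$$\beta_2-\lambda\beta_1=y_2y_5^2(K_0-2\lambda)=\tau\,\zeta_0^2y_2^2y_5^2+O(5).$$
These are the hypotheses of Lemma 6.1, with $M=3$, $k=4$ and $\gamma=\zeta_0^2y_2^2y_5^2$. ∎
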